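\documentclass[12pt]{amsart}
\usepackage{times,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\newtheorem{question}[teo]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\de}{\partial}
\newcommand{\oS}{\overline S}
\newcommand{\oR}{\overline R}
\newcommand{\Ja}{\mathcal J}
\newcommand{\Hess}{{\sf Hess}\,}
\newcommand{\half}{\tfrac12}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}

\begin{document}
\title[The extremal function of a ring]{The relative extremal function
for strongly linearly convex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}

Solutions of the homogeneous complex Monge-Amp\`ere equation are seldom
twice continuously differentiable. The main exceptions were found by
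Lempert \cite{Le1}, \cite{Le2}: the pluricomplex Green function of a
smooth strongly convex domain is smooth away from its pole, and so is the
Green function of the exterior, with pole at infinity. In both cases the
regularity comes from a foliation by analytic discs.

Between these two problems lies the Dirichlet problem on a ring. Let
$D_0\Subset D_1\Subset\C^n$, $n\geq2$, be domains with smooth boundary, let
$R=D_1\setminus\overline{D_0}$, and consider
\begin{equation}\label{MA}
\begin{cases}
u \hbox{ plurisubharmonic in } R,\\
(\de\overline\de u)^n=0 \quad\hbox{in } R,\\
u=j \quad\hbox{on } \de D_j,\quad j=0,1.
\end{cases}
\end{equation}
This problem arose in the work of Chern, Levine and Nirenberg \cite{CLN} on
intrinsic norms. Its weak solution, studied by Bedford and Taylor
\cite{BT}, is the {\sl relative extremal function}. Bedford and Forn\ae ss
\cite{BF} gave counterexamples to its regularity for strongly pseudoconvex
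boundaries. We shall assume that both domains are {\sl strongly linearly
convex}, that is, the real Hessian of a defining function is positive
definite on every complex tangent space. We then call $R$ a strongly
linearly convex ring. Any two nested strongly convex domains give an
example. In this setting P.~Guan \cite{Gu} proved $C^{1,1}$ regularity, and
Hu \cite{Hu2} proved that the gradient does not vanish and that the level
sets are uniformly strongly linearly convex. We use their results in the
following form:

\begin{teo}[Guan, Hu]\label{GH}
Let $R$ be a strongly linearly convex ring. Then $u\in C^{1,1}(\oR)$, and
there is $c>0$ such that $|du|\geq c$ on $\oR$ and, for almost every
$z\in R$, the real Hessian satisfies
\[
\Hess u_z(J,J)\geq c|J|^2\qquad\hbox{whenever } \de u_z(J)=0.
\]
\end{teo}

Higher regularity was obtained by Moriy\'on \cite{Mo} for small
perturbations of a spherical shell; see Chen, Feldman and Hu \cite{CFH} for
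a related result on short geodesics of K\"ahler potentials. Outside
perturbative or symmetric situations it has remained open, as far as we
know, whether Lempert's regularity theory extends to rings, and even
whether $u$ is of class $C^2$ when $D_0$ and $D_1$ are strongly convex.

This paper settles the question. We prove that {\sl for every strongly
linearly convex ring, $u\in C^{2,\alpha}(\oR)$ for some $\alpha>0$, and
that no fixed $\alpha$ works for all rings}.

The exponent has a dynamical meaning. We show that $\oR$ is foliated by
holomorphic images $f$ of the strip $\{0\leq\Re\zeta\leq1\}$, with
$u\circ f=\Re\zeta$ (Theorem \ref{strips} and Corollary \ref{diffeo}).
Vertical translation in the strips defines a flow on the level sets of $u$.
If $\mu$ is the maximal exponential growth rate of the differential of this
flow, then
\begin{equation}\label{mainformula}
0\leq \mu<\frac\pi2,\qquad\hbox{and}\qquad u\in C^r(\oR)\quad\hbox{for all }
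r<\frac\pi\mu
\end{equation}
(Theorem \ref{regularity}). In particular $u$ is smooth if $\mu=0$.

Next we show that \eqref{mainformula} is optimal. Every non-integer $r>2$
is the exact threshold of regularity for some ring in $\C^2$ bounded by
strongly convex real algebraic hypersurfaces, and for that ring $r=\pi/\mu$
(Theorem \ref{optimal}). Smoothness also fails for arbitrarily small real
analytic perturbations of a spherical shell (Corollary \ref{alldim}).

As a by-product, Calder\'on interpolation between two smooth strongly
convex norms on $\C^n$ gives norms of class $C^{2,\alpha}$, which need not
be smooth (Theorem \ref{calderon}).

The method is the one by which Bracci, Patrizio and Trapani \cite{BPT}
studied the pluricomplex Poisson kernel. They touch the solution from below
by a pluriharmonic function along each leaf, compute its Hessian on a
Jacobi field from the Hessian of the boundary by harmonic extension, and
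control the singular point of the leaf by the Phragm\'en-Lindel\"of
principle. In a ring each leaf has two singular points, the ends of the
strip, and nearby leaves may separate exponentially there. The Hessian
identity says that the square of a Jacobi field is comparable with a
positive harmonic function. We deduce that the field grows at a rate
strictly less than half of the Phragm\'en-Lindel\"of exponent $\pi$, and
this gap gives the regularity.

Other ideas are borrowed as well. Leaves for convex data were constructed
through extremal problems by S\l odkowski \cite{Sl} and by Berndtsson,
Cordero-Erausquin, Klartag and Rubinstein \cite{BCKR}; see also Semmes
\cite{Se}. The passage from an integral bound to an exponential one is
Datko's argument \cite{Da}. Trading a spectral gap for derivatives, in
exponentially weighted norms, is the method of invariant manifold theory
\cite{HPS}, \cite{VG}. Obstructions to regularity along one special leaf
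appear in \cite{BF}, in Lempert and Vivas \cite{LV}, and in Hu \cite{Hu1},
who found non-smooth geodesics between arbitrarily close K\"ahler
potentials. Our obstruction compares two solutions, and in this way detects
fractional exponents.

The paper is arranged as follows. Section one fixes notation and some
inequalities. In section two we construct the strips, and in section three
we estimate their Jacobi fields. Section four contains the proof of
\eqref{mainformula}, and section five the examples. Section six treats
interpolation of norms.

\section{Preliminaries}

Smooth means $C^\infty$. For non-integer $r$ we denote by $C^r$ the usual
H\"older class. The letters $c,C$ stand for positive constants which may
change from line to line. We put $z\cdot\xi=\sum z_k\xi_k$ and, for a real
function $v$,
\[
\nabla v=2\Big(\frac{\de v}{\de z_1},\dots,\frac{\de v}{\de z_n}\Big).
\]
Thus $dv(J)=\Re(\nabla v\cdot J)$ and
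$\Hess v(J,J')=\Re(d(\nabla v)(J)\cdot J')$.

From now on $R$ is a strongly linearly convex ring, and $\rho_j$ is a smooth
defining function of $D_j$, negative inside. We extend $u$ by zero to $D_0$.
Then $u$ is the largest plurisubharmonic function on $D_1$ which is at most
$1$ on $D_1$ and at most $0$ on $D_0$. On $R$ we have $0<u<1$, and $u$ is
{\sl maximal}: a plurisubharmonic function which lies below $u$ on the
boundary of an open subset of $R$ lies below $u$ in that subset
(see \cite{Kl}).

\begin{remark}
For strongly convex $D_0,D_1$, the two inequalities in Theorem \ref{GH} have
a short proof, so that in this case our results do not depend on
\cite{Hu2}. Assume $0\in D_0$. We have $u\geq c\,{\rm dist}(\cdot,D_0)$,
since the distance is convex, and $1-u\geq c\,{\rm dist}(\cdot,\de D_1)$ by
Hopf's lemma. For $a>1$ close to $1$ it follows that
$u(az)\geq u(z)+c(a-1)$ on the boundary of
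$a^{-1}D_1\setminus\overline{D_0}$, and hence inside by maximality. Thus
$|du|\geq c$.

By \cite{LLS}, the relative extremal function of a convex compact set in a
convex domain has convex sublevel sets. Apply this to the images of
$D_0,D_1$ under $z\mapsto z+Q(z-z_0)$, where $Q$ is a homogeneous quadratic
holomorphic map. These images are convex for $\|Q\|\leq\epsilon$, with
$\epsilon$ independent of $z_0\in R$. If $u$ is twice differentiable at $z_0$
and $du_{z_0}(J)=0$, we obtain
$\Hess u_{z_0}(J,J)\geq2\Re(\nabla u(z_0)\cdot Q(J))$. Maximizing over $Q$
gives the second inequality.
\end{remark}

Let
\[
L_j=\{(z,a\nabla\rho_j(z)): z\in\de D_j,\ a>0\}\subset\C^{2n}
\]
be the outer conormal bundle of $\de D_j$. It contains $(z,\nabla u(z))$ for
all $z\in\de D_j$. For vectors $V=(J,\Gamma)$, $V'=(J',\Gamma')$ of $\C^{2n}$
and for $\xi\in\C^n$ we set
\[
\sigma(V,V')=J\cdot\Gamma'-J'\cdot\Gamma,\qquad
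E_\xi(V)=\Re\big(J\cdot\Gamma-\kappa\,(\xi\cdot J)^2\big),
\]
where $\kappa$ is fixed by the next lemma. Note that $E_\xi(iV)=-E_\xi(V)$.

\begin{lemma}\label{ineq}
There are $\kappa,\delta,c,C>0$ with the following properties. Let
$z\in\oR$ and $\xi=\nabla u(z)$.
\begin{enumerate}
\item If $z'\in\oR$, $|z'-z|\leq\delta$ and
$V=(J,\Gamma)=(z'-z,\nabla u(z')-\xi)$, then
$\Re(J\cdot\Gamma)+\kappa|\xi\cdot J|^2\geq c|J|^2$.
\item If in addition $u(z')=u(z)$, then $c|V|^2\leq E_\xi(V)\leq C|J|^2$.
\item If $z\in\de D_j$ and $V,V'\in T_{(z,\xi)}L_j$, then
\[
\Re(\xi\cdot J)=0,\qquad \Re\sigma(V,V')=0,\qquad E_\xi(V)\geq c|J|^2,
\]
and $J=0$ implies $\Gamma\in\R\xi$. Moreover $L_j$ is totally real.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the Hessian of $u$ is bounded, Theorem \ref{GH} gives
\[
\Hess u(J,J)+C|\nabla u\cdot J|^2\geq c|J|^2\qquad(J\in\C^n)
\]
almost everywhere. Join $z$ to $z'$ by an arc $\gamma:[0,1]\to\oR$ which is
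a segment, either in $\C^n$ or in a chart straightening $\de R$. Then
$\gamma'=J+O(|J|^2)$. For almost all pairs $z,z'$ we can use the last
inequality in $\Re(J\cdot\Gamma)=\int_0^1\Hess u_\gamma(\gamma',J)$. This
gives (1) for $\kappa$ large and $\delta$ small, and then for all pairs by
continuity.

If $u(z')=u(z)$ then $\Re(\xi\cdot J)=O(|J|^2)$. Since
$-\Re(w^2)=|w|^2-2(\Re w)^2$ and $|\Gamma|\leq C|J|$, (2) follows after
decreasing $\delta$.

If $\xi=a\nabla\rho_j(z)$, the tangent vectors to $L_j$ have
$\Re(\xi\cdot J)=0$ and $\Gamma=a\,d(\nabla\rho_j)(J)+b\xi$ with $b\in\R$.
Hence $\Re(J\cdot\Gamma')=a\Hess\rho_j(J,J')$ is symmetric, and
$E_\xi(V)=a\Hess\rho_j(J,J)+\kappa|\xi\cdot J|^2\geq c|J|^2$ if $\kappa$ was
chosen large enough. If $V$ and $iV$ are both tangent then $E_\xi(V)=0$, so
$J=0$ and $\Gamma,i\Gamma\in\R\xi$. Thus $V=0$. The dilations
$(z,\xi)\mapsto(z,a\xi)$ give total reality at the other points of $L_j$.
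\end{proof}

Let $S=\{\zeta=\theta+it:0<\theta<1\}$ and $\de_jS=\{\Re\zeta=j\}$. Let
$\omega_\zeta$ be the harmonic measure of $S$ at $\zeta$. For $\zeta$ in a
compact set its density is $O(e^{-\pi|t|})$, and the density of
$\omega_{1/2+is}$ on either boundary line is $(2\cosh\pi(t-s))^{-1}$. We use
the {\sl Phragm\'en-Lindel\"of principle} in this form: a harmonic function
on $S$, continuous on $\oS$ and $O(e^{\beta|t|})$ for some $\beta<\pi$, is
the Poisson integral of its boundary values. In particular a holomorphic
function with such growth and with real boundary values is constant.

The space $C^\infty(\oS)$ carries the topology of uniform convergence of all
derivatives on compact subsets of $\oS$.

\section{Stationary strips}

A {\sl stationary strip} is a continuous map
$X=(f,g):\oS\to\oR\times\C^n$, holomorphic in $S$, such that
\[
u\circ f=\Re\zeta,\qquad g=\nabla u\circ f.
\]
Then $X(\de_jS)\subset L_j$, and differentiation gives
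\begin{equation}\label{norm}
g\cdot f'\equiv1.
\end{equation}
The map $g$ plays the role of Lempert's dual map. The translates
$X(\cdot+it)$ are again stationary strips.

\begin{teo}\label{strips}
Let $z\in R$ and $\zeta_0\in S$ satisfy $u(z)=\Re\zeta_0$. There is a unique
stationary strip with $f(\zeta_0)=z$. Stationary strips are smooth on $\oS$,
and their derivatives of each order are bounded on $\oS$ by a constant
independent of the strip.
\end{teo}

Since $u$ is only known to be $C^{1,1}$, we cannot integrate the kernel of
$\de\overline\de u$. We first construct the leaves locally, together with
pluriharmonic functions which support $u$ along them.

\begin{lemma}\label{local}
For $z,\zeta_0$ as above there is a unique holomorphic germ $f$ at $\zeta_0$
with $f(\zeta_0)=z$ and $u\circ f=\Re\zeta$. The map $\nabla u\circ f$ is
holomorphic, and $|f'(\zeta_0)|\leq C$ with $C$ independent of $z$. The germ
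is defined on a disc whose radius is bounded below when $z$ stays in a
compact subset of $R$.
\end{lemma}

\begin{proof}
Choose unitary coordinates $(\tau,w)\in\C\times\C^{n-1}$ centered at $z$,
with $\nabla_wu(0)=0$. For small $r>0$ the set $\{|\tau|\leq r,|w|\leq r\}$
lies in $R$, and on it, by Lemma \ref{ineq}(1),
\begin{equation}\label{convex}
\Re\big((\nabla_wu(\tau,w')-\nabla_wu(\tau,w))\cdot(w'-w)\big)\geq c|w'-w|^2.
\end{equation}
In this proof $c$ and $C$ do not depend on $z$ or $r$. Let $\epsilon$ be a
small fixed multiple of $r^2$. Integrals and $L^2$ norms refer to the
normalized measure on $|\tau|=\epsilon$.

The holomorphic maps $F:\{|\tau|<\epsilon\}\to\{|w|\leq r\}$ with $F(0)=0$
form a weakly compact convex subset of the Hardy space $H^2$. Let $F$
minimize on it the continuous convex functional $\int u(\tau,F(\tau))$, and
put $G(\tau)=\nabla_wu(\tau,F(\tau))$ for $|\tau|=\epsilon$. Then
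\begin{equation}\label{varineq}
\int\Re\big(G\cdot(\tilde F-F)\big)\geq0
\end{equation}
for every competitor $\tilde F$. Write $F_t(\tau)=F(e^{it}\tau)$ and
$G_t(\tau)=G(e^{it}\tau)$. Take $\tilde F=F_t$ and $\tilde F=F_{-t}$, rotate
the variable in the second inequality, and add. We find
$\int\Re((G_t-G)\cdot(F_t-F))\leq0$. Since $\nabla u$ is Lipschitz,
$G_t=\nabla_wu(\tau,F_t)+O(\epsilon|t|)$, so \eqref{convex} yields
\[
\|F_t-F\|_{L^2}\leq C\epsilon|t|.
\]
If $F=\sum_{k\geq1}a_k(\tau/\epsilon)^k$, this gives
$\sum k^2|a_k|^2\leq C\epsilon^2$. Therefore $F$ is continuous on the closed
disc, $|F|\leq C\epsilon<r$, and $|F'(0)|\leq C$. We may now take
$\tilde F=F+\tau^kv$ in \eqref{varineq}, for any $k\geq1$ and any small
$v\in\C^{n-1}$. It follows that $G$ extends holomorphically to the disc, and
$|G|\leq C\epsilon$.

Let $b$ be the harmonic extension of the boundary values of
$u(\tau,F(\tau))$. Consider the pluriharmonic function
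\[
\ell(\tau,w)=b(\tau)+\Re\big(G(\tau)\cdot(w-F(\tau))\big),
\qquad |\tau|\leq\epsilon,\ |w|\leq r.
\]
For $|\tau|=\epsilon$ we have $\ell\leq u$ by convexity in $w$. For $|w|=r$
we have $\ell\leq u(0)+C\epsilon$ and $u\geq u(0)+cr^2-C\epsilon$, so again
$\ell\leq u$. By maximality $\ell\leq u$ throughout. On the graph of $F$ we
have $u\leq b=\ell$ by subharmonicity. Thus $u=\ell$ on the graph, and
$\nabla u=\nabla\ell$ is holomorphic on it. By \eqref{convex}, $u>\ell$ off
the graph.

Let $B$ be holomorphic with $\Re B=b$ and $B(0)=\zeta_0$. Then
$|B'(0)|=|\nabla u(0)|\geq c$ and $|b-b(0)|\leq C\epsilon$. So $B$ has a
local inverse on a disc of radius $c\epsilon$ about $\zeta_0$, and
$f=(B^{-1},F\circ B^{-1})$ has the required properties. If $\tilde f$ is
another such germ, $(u-\ell)\circ\tilde f$ is harmonic, non-negative and
zero at $\zeta_0$. Hence $\tilde f$ takes values in the graph, and
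$\tilde f=f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strips}]
Continue the germ of Lemma \ref{local} along a path in $S$. Since
$u\circ f=\Re\zeta$, its values stay in a compact subset of $R$, so the
continuation never stops. By the monodromy theorem we obtain $f:S\to R$,
and $|f'|\leq C$. Thus $X=(f,\nabla u\circ f)$ is holomorphic and uniformly
Lipschitz. It extends to $\oS$, with boundary values in fixed compact
subsets of $L_0$ and $L_1$.

A holomorphic map of a half disc which is bounded in $W^{1,p}$, $p>2$, and
sends the diameter into a compact part of a smooth maximal totally real
submanifold, is smooth up to the diameter, with uniform bounds on a smaller
half disc \cite[Appendix B.4]{MS}. This gives the last assertion.
\end{proof}

Let $\Sigma=\{u=\half\}$, a compact $C^{1,1}$ hypersurface. For $z\in\Sigma$
let $X_z=(f_z,g_z)$ be the stationary strip with $f_z(\half)=z$. The
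stationary strips form a compact subset of $C^\infty(\oS)$. So
$z\mapsto X_z$ is continuous, by uniqueness, and
\[
\Psi_t(z)=f_z(\half+it)
\]
is a continuous flow on $\Sigma$.

\begin{prop}\label{lip}
For all $T>0$ and $m\geq0$, the map $z\mapsto X_z$ is Lipschitz from $\Sigma$
to $C^m(\oS\cap\{|t|\leq T\})$.
\end{prop}

\begin{proof}
Let $V=(J,\Gamma)=X_{z'}-X_z$. We may assume $|z'-z|$ so small that
$|J|\leq\delta$ for $|t|\leq T+2$. On this rectangle the function
$E_{g_z}(V)$ is harmonic and, by Lemma \ref{ineq}(2), comparable with
$|V|^2$. Being non-negative, its area integral over $\{|t|\leq T+1\}$ is at
most a constant times its value at $\half$. Hence the $L^2$ norm of $V$
there is at most $C|z'-z|$.

If $\varrho=0$ is a local system of equations for $L_j$, then $V$ satisfies
on $\de_jS$ the linear condition $\big(\int_0^1d\varrho(X_z+sV)\,ds\big)V=0$.
Its coefficients have uniformly bounded derivatives. For $z'$ close to $z$
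its kernel is close to $T_{X_z}L_j$, hence totally real. The elliptic
estimates for linear Riemann-Hilbert problems now bound the $C^m$ norm of
$V$ on $\{|t|\leq T\}$ by the above $L^2$ norm.
\end{proof}

\section{The growth of Jacobi fields}

A {\sl Jacobi field} along a stationary strip $X=(f,g)$ is a smooth map
$V=(J,\Gamma):\oS\to\C^{2n}$, holomorphic in $S$, with $V\in T_XL_j$ on
$\de_jS$. We call it {\sl slow} if $V=O(e^{\beta|t|})$ for some
$\beta<\pi/2$. The slow fields form a real vector space $\Ja_X$, which
contains the bounded fields
\[
V_0=(0,g),\qquad V_1=iX'.
\]

\begin{teo}\label{jacobi}
The map $z\mapsto X_z$ is of class $C^1$ from $\Sigma$ to $C^\infty(\oS)$, and
\[
\Ja_{X_z}=\R V_0\oplus dX_z(T_z\Sigma),
\]
where $dX_z$ is its differential at $z$. In particular $\dim\Ja_X=2n$ and the
flow $\Psi_t$ is $C^1$. Moreover
\begin{equation}\label{mu}
\mu:=\lim_{t\to+\infty}\frac1t\log\max_{z\in\Sigma,\ \pm}\|d\Psi_{\pm t}(z)\|
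\end{equation}
satisfies $0\leq\mu<\pi/2$.
\end{teo}

We need two lemmas. The first is the counterpart of the argument used in
\cite[Section 4]{BPT} to prove the strong convexity of horospheres.

\begin{lemma}\label{positive}
Let $V\in\Ja_X$. Then $\Re(g\cdot J)\equiv0$ and $E_g(V)\geq0$. If $E_g(V)$
vanishes at a point of $S$, then $V\in\R V_0$.
\end{lemma}

\begin{proof}
The Phragm\'en-Lindel\"of principle applies to the harmonic functions
$\Re(g\cdot J)$ and $E_g(V)$. By Lemma \ref{ineq}(3) the first is zero and
\[
E_g(V)(\zeta)\geq c\int_{\de S}|J|^2\,d\omega_\zeta.
\]
If the left side vanishes, then $J\equiv0$ and $\Gamma=ag$ on $\de S$ with
$a$ real. By \eqref{norm}, $a$ is the boundary value of the holomorphic
function $\Gamma\cdot f'$. Hence $a$ is constant.
\end{proof}

The second lemma concerns one complex variable only. A positive harmonic
function on $S$ can grow like $e^{\pi|t|}$. This cannot happen if it is
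comparable with the square of the norm of a holomorphic map.

\begin{lemma}\label{gap}
Let $V:\oS\to\C^N$ and $E:\oS\to\R$ be continuous, with $V$ holomorphic and
$E$ harmonic in $S$. Suppose that $|V|^2\leq E\leq K|V|^2$. There are
$\beta_0<\pi/2$ and $C$, depending only on $K$, such that
\[
|V(\half+it)|\leq Ce^{\beta_0|t|}|V(\half)|.
\]
\end{lemma}

\begin{proof}
Put $v(t)=|V(\half+it)|$ and $m(t)=|V(it)|+|V(1+it)|$. Since $|V|^2$ has a
harmonic majorant, $V$ belongs to the Hardy space $H^2$ and is the Poisson
integral of its boundary values. Thus
$v(t)\leq C\int m(t')e^{-\pi|t-t'|}dt'$. Multiply by $e^{-\pi|t-s|/2}$, which
is at most $e^{-\pi|t'-s|/2}e^{\pi|t-t'|/2}$, and use Young's inequality.
For every $s\in\R$ we get
\begin{align*}
\int v(t)^2e^{-\pi|t-s|}dt&\leq C\int m(t)^2e^{-\pi|t-s|}dt
\leq C\int_{\de S}E\,d\omega_{1/2+is}\\
&\leq CE(\half+is)\leq C_1v(s)^2.
\end{align*}
The third inequality holds because $E$ is non-negative and harmonic.
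Therefore $W(s)=\int_s^\infty v(t)^2e^{-\pi t}dt$ satisfies $W\leq-C_1W'$, and
\[
W(s)\leq e^{-s/C_1}W(0)\leq C_1e^{-s/C_1}v(0)^2\qquad(s\geq0).
\]
Harnack's inequality for $E$ gives $v(s)^2\leq Ce^{\pi s}W(s)$. This proves
the estimate for positive $t$, with $2\beta_0=\pi-1/C_1$. The case of
negative $t$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobi}]
Let $z_k\neq z_k'$ tend to $z$ in $\Sigma$, and suppose that
$(z_k'-z_k)/|z_k'-z_k|\to v\in T_z\Sigma$. By Proposition \ref{lip} the
quotients $(X_{z_k'}-X_{z_k})/|z_k'-z_k|$ are relatively compact in
$C^\infty(\oS)$. Any limit $V=(J,\Gamma)$ is a Jacobi field along $X=X_z$,
and by \eqref{norm} it satisfies
\begin{equation}\label{normalized}
J(\half)=v,\qquad \Gamma\cdot f'+g\cdot J'=0.
\end{equation}
By Lemma \ref{ineq}(2), $c|V|^2\leq E_g(V)\leq C|V|^2$ on all of $\oS$. So
Lemma \ref{gap} gives $|V(\half+it)|\leq Ce^{\beta_0|t|}$, with
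$\beta_0<\pi/2$ and $C$ independent of $z$ and $v$. Proposition \ref{lip},
applied to the translated strips, gives
$|V(\theta+it)|\leq C|J(\half+it)|$ for $0\leq\theta\leq1$. Hence $V$ is slow.

By Lemma \ref{positive}, two slow fields with the same $J(\half)$ differ by a
real multiple of $V_0$. The second equation in \eqref{normalized} determines
this multiple. Thus $V$ depends only on $z$ and $v$, and linearly on $v$.
This proves that $z\mapsto X_z$ is strictly differentiable at every point,
hence $C^1$. Every slow field has $J(\half)\in T_z\Sigma$ by Lemma
\ref{positive}, and the formula for $\Ja_X$ follows.

Finally $d\Psi_t(z)v=J(\half+it)$. The limit \eqref{mu} exists by
submultiplicativity, and $0\leq\mu\leq\beta_0$.
\end{proof}

By Theorem \ref{jacobi} and Proposition \ref{lip}, for every $\beta>\mu$ and
$m\geq0$ we have
\begin{equation}\label{growth}
|V^{(m)}(\theta+it)|\leq Ce^{\beta|t|}|V(\half)|,\qquad V\in\Ja_X,
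\end{equation}
with $C$ independent of $X$. A {\sl fundamental matrix} along $X$ is a complex
$2n\times2n$ matrix $M(\zeta)$ whose columns form a real basis of $\Ja_X$. We
say that it is {\sl normalized at $s\in\R$} if the columns of $M(\half+is)$
are orthonormal in $\C^{2n}=\R^{4n}$.

\begin{cor}\label{fund}
The determinant of a fundamental matrix $M$ is a non-zero constant, and
$T_XL_j=M\,\R^{2n}$ on $\de_jS$. If $M$ is normalized at $s$ and $\beta>\mu$,
then $M$, $M^{-1}$ and each of their derivatives are $O(e^{\beta|t-s|})$,
uniformly in $X$ and $s$.
\end{cor}

\begin{proof}
Suppose $V,V'\in\Ja_X$ and $V(\half)=iV'(\half)$. Then $E_g(V)=-E_g(V')$ at
$\half$. By Lemma \ref{positive} both fields lie in $\R V_0$, so both vanish.
Hence $M(\half)$ is invertible. The space $\Ja_X$ depends continuously on $X$,
so $M(\half)^{-1}$ is uniformly bounded if $M$ is normalized at $0$.

For $V,V'\in\Ja_X$ the holomorphic function $\sigma(V,V')$ is imaginary on
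$\de S$ and grows at a rate less than $\pi$. It is therefore constant. If
$\Omega$ is the matrix of $\sigma$, this says that $M^T\Omega M$ is a constant
invertible matrix $A$. So $\det M$ is constant and $M^{-1}=A^{-1}M^T\Omega$.
The description of $T_XL_j$ follows by counting dimensions. The bounds follow
from \eqref{growth} and translation.
\end{proof}

\begin{cor}\label{diffeo}
The map $\Theta(\theta,z)=f_z(\theta)$ is a $C^1$ diffeomorphism of
$[0,1]\times\Sigma$ onto $\oR$.
\end{cor}

\begin{proof}
Suppose $af'(\theta)+J(\theta)=0$, with $a\in\R$ and $V=(J,\Gamma)=dX_z(v)$.
Pairing with $g(\theta)$ and taking real parts gives $a=0$, so $J(\theta)=0$.
If $0<\theta<1$, Lemma \ref{positive} gives $V\in\R V_0$. If $\theta$ is $0$
or $1$, then $V(\theta)\in\R V_0(\theta)$ by Lemma \ref{ineq}(3), and again
$V\in\R V_0$ because $M(\theta)$ is invertible. In both cases $v=J(\half)=0$.

Thus $\Theta$ is a local diffeomorphism of compact manifolds with boundary.
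It is bijective between the interiors by Theorem \ref{strips}, and hence
bijective.
\end{proof}

Since $f_z(\theta+it)=\Theta(\theta,\Psi_tz)$, the stationary strips foliate
$\oR$, and $\Theta$ conjugates the flows which they induce on the different
level sets.

\section{Regularity}

\begin{teo}\label{regularity}
Let $R\subset\C^n$ be a strongly linearly convex ring, let $u$ solve
\eqref{MA}, and let $\mu\in[0,\pi/2)$ be given by \eqref{mu}. Then
$u\in C^r(\oR)$ for every $r<\pi/\mu$. In particular
$u\in C^{2,\alpha}(\oR)$ for some $\alpha>0$, and $u\in C^\infty(\oR)$ if
$\mu=0$.
\end{teo}

The proof rests on an estimate for the inhomogeneous Jacobi equation. Fix an
arbitrary integer $m\geq1$, on which the constants may depend. For a map $V$
on $\oS$ or on $\de S$, let $|V|_s$ be its $C^{m+1/2}$ norm on
$\{|t-s|\leq1\}$, and put
\[
\|V\|_\gamma=\sup_{s\in\R}e^{-\gamma|s|}|V|_s.
\]
Products satisfy $\|VW\|_{\gamma+\gamma'}\leq C\|V\|_\gamma\|W\|_{\gamma'}$,
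and $\log\|V\|_\gamma$ is convex in $\gamma$.

\begin{lemma}\label{linear}
Let $\mu<\gamma<\pi-\mu$ and let $X$ be a stationary strip. Let $V$ be smooth
on $\oS$ and holomorphic in $S$, with $\|V\|_\gamma<\infty$. Suppose that
$V-e\in T_XL_j$ on $\de_jS$, $j=0,1$, where $e$ is smooth on $\de S$ and
$\|e\|_\gamma<\infty$. Then there is $V^\circ\in\Ja_X$ such that
\[
\|V-V^\circ\|_\gamma\leq C\|e\|_\gamma,
\]
with $C$ independent of $X$, $V$ and $e$.
\end{lemma}

\begin{proof}
Choose $\beta$ with $\mu<\beta<\min(\gamma,\pi-\gamma)$. By a partition of
unity write $e=\sum_{k\in\mathbb Z}e_k$, with $e_k$ supported in
$\{|t-k|<1\}$ and $|e_k|_k\leq Ce^{\gamma|k|}\|e\|_\gamma$. Let $M_k$ be a
fundamental matrix normalized at $k$. Let $Y_k$ be a bounded holomorphic
solution of the Schwarz problem
\[
\Im Y_k=\Im(M_k^{-1}e_k)\quad\hbox{on }\de S.
\]
It is determined up to a real constant vector. In the variable
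$e^{i\pi(\zeta-ik)}$ it extends holomorphically, by reflection, across $0$ and
$\infty$, where it takes real values. We choose the constant so that
$Y_k\to0$ as $t\to-\infty$ if $k\geq0$, and as $t\to+\infty$ if $k<0$.

For $k\geq0$, Privalov's theorem and this reflection give
$|Y_k|_s\leq C|e_k|_k\min(1,e^{-\pi(k-s)})$. By Corollary \ref{fund},
\[
|M_kY_k|_s\leq C\|e\|_\gamma\,e^{\gamma k}\cdot
\begin{cases}
e^{\beta(s-k)},& s\geq k,\\
e^{-(\pi-\beta)(k-s)},& s\leq k.
\end{cases}
\]
Since $\beta<\gamma<\pi-\beta$, the sum over $k\geq0$ is at most
$C\|e\|_\gamma e^{\gamma|s|}$. The terms with $k<0$ are treated
symmetrically. So $W=\sum M_kY_k$ is holomorphic,
$\|W\|_\gamma\leq C\|e\|_\gamma$, and $W-e\in T_XL_j$ on $\de_jS$.

The map $M_0^{-1}(V-W)$ is real on $\de S$ and is $O(e^{(\beta+\gamma)|t|})$,
with $\beta+\gamma<\pi$. It is thus constant, which means that $V-W\in\Ja_X$.
\end{proof}

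\begin{proof}[Proof of Theorem \ref{regularity}]
Fix a non-integer $s>1$ with $(s+1)\mu<\pi$, and then $\beta>\mu$ with
$s\beta<\pi-\mu$. It suffices to prove that $\nabla u\in C^s(\oR)$.

We first choose parameters. Consider all maps $(f_z,ag_z)$ with $z\in\Sigma$
and $a$ near $1$. The dilation $(z,\xi)\mapsto(z,a\xi)$ preserves $L_0$ and
$L_1$, so Lemma \ref{linear} and \eqref{growth} hold along these maps too. By
Theorem \ref{jacobi} their values at $\half$ form a $C^1$ submanifold of
$\C^{2n}$, with tangent spaces $\{V(\half):V\in\Ja_X\}$. Near a given point
choose a real linear map $\Pi:\C^{2n}\to\R^{2n}$ which restricts to a chart
on it. We obtain a $C^1$ family $X_p$, with $p$ in a small ball
$B\subset\R^{2n}$, such that
\begin{equation}\label{chart}
\Pi X_p(\half)=p,
\end{equation}
and $\Pi$ is uniformly injective on the tangent spaces. By Lemma \ref{linear}
and \eqref{growth}, if $V,e,\gamma$ are as in that lemma along $X_p$, then
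\begin{equation}\label{apriori}
\Pi V(\half)=0\quad\Longrightarrow\quad\|V\|_\gamma\leq C\|e\|_\gamma.
\end{equation}

We prove by induction on the integer $k$, $1\leq k<s$, that $p\mapsto X_p$ has
partial derivatives of order at most $k$ with values in $C^\infty(\oS)$, and
that for every choice of $m$
\begin{equation}\label{induction}
\|\de_p^IX_p\|_{|I|\beta}\leq C,\qquad |I|\leq k.
\end{equation}
For $k=1$ this follows from Theorems \ref{strips}, \ref{jacobi} and
\eqref{growth}. Assume it for some $k<s$.

Let $\varpi$ denote, on $\de_jS$, a smooth map $\C^{2n}\to\C^{2n}$ which is a
retraction onto $L_j$ near the compact part of $L_j$ met by our family. Then
$X_p=\varpi(X_p)$ on $\de S$, and $d\varpi(X_p)$ takes values in $T_{X_p}L_j$.
For $|I|=k$, differentiation gives
\[
\de_p^IX_p-d\varpi(X_p)\,\de_p^IX_p=R_I(p)\quad\hbox{on }\de S.
\]
Here $R_I$ is a sum of terms
$d^l\varpi(X_p)(\de_p^{I_1}X_p,\dots,\de_p^{I_l}X_p)$ with $l\geq2$,
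$|I_i|\geq1$ and $\sum|I_i|=k$. In particular it involves only derivatives of
order less than $k$.

Put $V=\de_p^IX_{p'}-\de_p^IX_p$. By \eqref{chart}, $\Pi V(\half)=0$. On $\de S$
we have $V-d\varpi(X_p)V=e$, where
\[
e=\big(d\varpi(X_{p'})-d\varpi(X_p)\big)\de_p^IX_{p'}+R_I(p')-R_I(p).
\]
By \eqref{induction} and the mean value theorem,
\[
\|e\|_{k\beta}\leq C,\qquad \|e\|_{(k+1)\beta}\leq C|p'-p|.
\]
Let $\alpha=\min(1,s-k)$. By convexity
$\|e\|_{(k+\alpha)\beta}\leq C|p'-p|^\alpha$. Since
$\mu<(k+\alpha)\beta<\pi-\mu$, \eqref{apriori} gives
\begin{equation}\label{holder}
\|\de_p^IX_{p'}-\de_p^IX_p\|_{(k+\alpha)\beta}\leq C|p'-p|^\alpha.
\end{equation}
In particular the derivatives of order $k$ are continuous.

Suppose that $k+1<s$, so $\alpha=1$. Take $p'=p+\epsilon v$, with $v$ a
coordinate vector. As $\epsilon\to0$, the quotient $e/\epsilon$ converges in
$C^\infty(\de S)$ and stays bounded in $\|\cdot\|_{(k+1)\beta}$. Hence it
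converges in $\|\cdot\|_{s\beta}$. By \eqref{apriori}, applied to differences
of these quotients, $V/\epsilon$ converges in $\|\cdot\|_{s\beta}$. So the
derivatives of order $k+1$ exist, and by \eqref{holder} they satisfy
\eqref{induction}. This completes the induction.

At the last step $k+\alpha=s$. Thus \eqref{holder} shows that $X_p(\theta)$
and its $\zeta$-derivatives are of class $C^s$ in
$(\theta,p)\in[0,1]\times B$. The dilation factor
$a=(g_p\cdot f_p')(\half)$ is then a $C^s$ function with non-zero
differential, so $B'=\{a=1\}$ is a $C^s$ hypersurface of $B$. By Corollary
\ref{diffeo}, $(\theta,p)\mapsto f_p(\theta)$ is a $C^s$ diffeomorphism of
$[0,1]\times B'$ onto a relatively open subset of $\oR$, and such subsets
cover $\oR$. Since $\nabla u(f_p(\theta))=g_p(\theta)$ for $p\in B'$, we
conclude that $\nabla u\in C^s(\oR)$.
\end{proof}

\section{Closed leaves and optimality}

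\begin{teo}\label{optimal}
Let $r>2$ be a non-integer. There are strongly convex domains
$D_0\Subset D_1\Subset\C^2$, with smooth real algebraic boundaries, for which
$\mu=\pi/r$ and the following hold:
\begin{enumerate}
\item $u\in C^{r'}(\oR)$ for every $r'<r$;
\item for no $r'>r$ is the level set $\Sigma$, or the function $u$ in $R$, of
class $C^{r'}$.
\end{enumerate}
\end{teo}

We begin with a general obstruction, valid in every dimension. Suppose that
$\Psi_\tau(z_0)=z_0$ for some $z_0\in\Sigma$ and $\tau>0$. We call
$f_{z_0}(\oS)$ a {\sl closed leaf}. Its {\sl exponent} $\lambda$ is defined by
requiring $e^{\lambda\tau}$ to be the larger of the spectral radii of
$d\Psi_{\tau}(z_0)$ and $d\Psi_{-\tau}(z_0)$. Clearly $\lambda\leq\mu$.

\begin{prop}\label{obstruction}
Let $R$ have a closed leaf with exponent $\lambda>0$, and assume that
$\pi/\lambda$ is not an integer. Let $\gamma=f_{z_0}(\de_0S)$. Let
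$\tilde D_0\subset D_0$ be a strongly linearly convex domain with smooth
defining function $\rho_0+\psi$. Assume that
$\de\tilde D_0\cap\de D_0=\gamma$ and that
$0\leq\psi\leq C\,{\rm dist}(\cdot,\gamma)^N$ for some integer $N>\pi/\lambda$.
Let $\tilde u$ be the solution for the pair $\tilde D_0,D_1$. If
$r>\pi/\lambda$, then $\Sigma$ and $\tilde\Sigma=\{\tilde u=\half\}$ are not
both of class $C^r$.
\end{prop}

\begin{proof}
We have $\tilde u\geq u$, while $\tilde u\circ f_{z_0}\leq\Re\zeta$ by
subharmonicity. So $\tilde u$ and $u$ agree to first order along the leaf,
and $X_{z_0}$ is a stationary strip for both rings. Since $N>\pi/\lambda>2$,
the Jacobi fields along it are the same for both rings. Hence so is the
exponent.

We first bound $\tilde u-u$ from above near $z_0$. Let $\beta>\lambda$. Choose
a multiple $T$ of $\tau$ with $\|d\Psi_{\pm T}(z_0)\|<e^{\beta T}$. Iterating
$\Psi_{\pm T}$ as long as the orbit stays near $z_0$, and using the
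boundedness of $\Sigma$ afterwards, we get
\[
|\Psi_ty-\Psi_tz_0|\leq Ce^{\beta|t|}|y-z_0|\qquad(y\in\Sigma,\ t\in\R).
\]
Let $z=f_y(\theta)$ be close to $z_0$ and put $d=|z-z_0|$. By Corollary
\ref{diffeo}, ${\rm dist}(f_y(it),\gamma)\leq Ce^{\beta|t|}d$. The function
$(\tilde u-u)\circ f_y$ is bounded and subharmonic. It vanishes on $\de_1S$,
and on $\de_0S$ it is at most $C\psi\circ f_y$, because $\tilde u$ is
Lipschitz. As $N\beta>\pi$,
\begin{equation}\label{upper}
0\leq(\tilde u-u)(z)\leq C\int_\R\min(1,e^{\beta|t|}d)^Ne^{-\pi|t|}dt
\leq Cd^{\pi/\beta}.
\end{equation}

Suppose that both level sets are $C^r$. Decreasing $r$, we may assume that
$k<\pi/\lambda<r<k+1$ for an integer $k$. Write the two sets as graphs over
their common tangent space at $z_0$. The difference of the graph functions is
$C^r$, and its modulus is comparable with $\tilde u-u$ at the corresponding
point of $\tilde\Sigma$. By \eqref{upper}, with $\beta$ close to $\lambda$,
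its Taylor polynomial of degree $k$ vanishes. Therefore
\begin{equation}\label{toosmall}
(\tilde u-u)(z)\leq C|z-z_0|^r\qquad(z\in\tilde\Sigma).
\end{equation}

Choose $\beta'$ with $\pi/r<\beta'<\lambda$. Let $\tilde\Psi_t$ be the flow of
the second ring. Assume that $d\tilde\Psi_\tau(z_0)$ has spectral radius
$e^{\lambda\tau}$; otherwise reverse time. The strong unstable manifold
theorem for $C^1$ diffeomorphisms \cite{HPS} gives $z_1\in\tilde\Sigma$,
$z_1\neq z_0$, with
\[
|\tilde\Psi_{-l\tau}z_1-z_0|\leq Ce^{-\beta'l\tau},\qquad l=1,2,\dots
\]
The point $z_1$ is not on the closed leaf, whose points in $\tilde\Sigma$ are
fixed by $\tilde\Psi_\tau$. Let $\tilde f$ be the strip of the second ring with
$\tilde f(\half)=z_1$. By Corollary \ref{diffeo},
$\tilde f(0)\in\de\tilde D_0\setminus\gamma\subset D_0$. The function
\[
v=(\tilde u-u)\circ\tilde f=\Re\zeta-u\circ\tilde f
\]
is non-negative and superharmonic, and equals $\Re\zeta$ near $\zeta=0$. So it
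is positive in $S$. Comparison with the Green function of $S$ gives
$v(\half+it)\geq ce^{-\pi|t|}$. Together with \eqref{toosmall} this yields
$e^{-\pi l\tau}\leq Ce^{-r\beta'l\tau}$ for all $l$, which contradicts
$r\beta'>\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Put $\lambda=\pi/r$ and $h=\sin\lambda\in(0,1)$, and fix an integer $m$ with
$2m>r$. In coordinates $(z,w)$, $w=x+iy$, define
\begin{gather*}
P_0=(1+h)x^2+(1-h)y^2+K|w|^{2m},\qquad P_1=(1-h)x^2+(1+h)y^2,\\
D_j=\{e^{-2j}|z|^2+P_j(w)<1\},\qquad j=0,1.
\end{gather*}
These domains are strongly convex. We take $K$ so large that $D_0\Subset D_1$
and $1-P_1>(1-h)/(1+h)$ on $\overline{D_0}$.

Since $\log|z|\leq j$ on $D_j$, we have $u\geq\log|z|$. On the annulus
$\oR\cap\{w=0\}$ equality holds, by subharmonicity. So this annulus is a closed
leaf, with $f=(e^\zeta,0)$ and $g=(e^{-\zeta},0)$. A holomorphic field
$((0,J),(0,\Gamma))$ along it is a Jacobi field exactly when
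\begin{equation}\label{RH}
\Gamma=\overline J+(-1)^jhJ\quad\hbox{on }\de_jS.
\end{equation}
This problem has the solutions
\begin{equation}\label{modes}
J_\pm=\exp\big(\pm i(\tfrac\pi4-\lambda(\zeta-\half))\big),\qquad
\Gamma_\pm=\mp i\cos\lambda\;J_\pm,
\end{equation}
because $\overline{J_\pm}/J_\pm=\mp i\cos\lambda+(2j-1)\sin\lambda$ on $\de_jS$.
They satisfy $|J_\pm|=e^{\pm\lambda t}$, so they are slow, and together with
$V_0,V_1$ they form a basis of $\Ja_X$. Thus the exponent of the leaf is
$\lambda$. Proposition \ref{obstruction} applies to any two values of $K$, with
$N=2m$. Hence (2) holds for every large $K$, with at most one exception.

It remains to prove that $\mu=\lambda$, for then (1) follows from Theorem
\ref{regularity}. The uniform growth rate of a continuous subadditive cocycle
over a flow on a compact metric space is the supremum of its growth rates
with respect to the ergodic invariant measures \cite{Sc}. So it suffices to
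consider a strip $X=(f,g)$ which is Oseledets regular, in both time
directions, for the cocycle given by translation on the spaces $\Ja_X$. We
show that its four Lyapunov exponents vanish unless $X$ parametrizes the leaf
above. By Corollary \ref{fund} the sum of the exponents is zero. Bounded
fields lie in the subspace of exponent zero. Hence, if some exponent is
non-zero, the exponents are $0,0,\nu,-\nu$, and the bounded fields are spanned
by $V_0,V_1$. Assume that this is the case, and write $f=(f_1,f_2)$,
$g=(g_1,g_2)$.

The rotations $(z,w)\mapsto(e^{is}z,w)$ preserve $u$. They give the bounded
Jacobi field $((if_1,0),(-ig_1,0))$, which must equal $aV_1+bV_0$ with
$a,b\in\R$.

If $a=0$ then $f_1\equiv0$, so the rotations fix $X$ and act on $\Ja_X$. They
fix $V_0$ and $V_1$, and preserve the two Oseledets lines of exponents
$\pm\nu$. So they act trivially. This is impossible, since the values
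$J(\half)$ fill a space of real dimension three, and the fixed space of the
rotations in $\C^2$ has real dimension two.

If $a\neq0$ then $f_2$ is a constant $w_0$ and $f_1'=f_1/a$. By \eqref{norm},
$f_1g_1=a$. It follows that $b=0$ and that $g_2$ is constant. Put
$\phi_j=-\log(1-P_j)$. At the points $((z,w),(\xi_1,\xi_2))$ of $L_j$ with
$z\neq0$ we have
\begin{equation}\label{conormal}
\frac{\xi_2}{z\xi_1}=\frac{\de\phi_j}{\de w}(w).
\end{equation}
So $w_0$ is a critical point of $\phi_0-\phi_1$. We claim that the Hessian of
$\phi_0-\phi_1$ at $w_0$ is not definite.

Translation by $it$, followed by rotation by $-t/a$, defines a one-parameter
group of linear maps of $\Ja_X$. The real parts of the eigenvalues of its
generator are $0,0,\pm\nu$, so $\nu$ is an eigenvalue. Let $V=(J,\Gamma)$ be a
corresponding eigenvector. Then $J_2\not\equiv0$. Indeed, otherwise
$g_1J_1=g\cdot J$ would be an imaginary constant, $J$ would be a real multiple
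of $if'$, and $V$ would be a combination of $V_0,V_1$. Let $G$ be the derivative
of $\xi_2/(z\xi_1)$ at $X$ in the direction $V$. Both $J_2$ and $G$ are
holomorphic and are multiplied by $e^{\nu t}$ under translation by $it$. Hence
$J_2$ has no zeros and $G=QJ_2$ for a constant $Q$. Differentiating
\eqref{conormal} we find
\[
QJ_2=a_j\overline{J_2}+b_jJ_2\ \hbox{ on }\de_jS,\qquad
a_j=\frac{\de^2\phi_j}{\de w\de\overline w}(w_0)>0,\quad
b_j=\frac{\de^2\phi_j}{\de w^2}(w_0).
\]
Thus $|Q-b_j|=a_j$ for $j=0,1$, and $|a_0-a_1|\leq|b_0-b_1|$. This proves the
claim.

Now put $q=(1-P_0(w_0))/(1-P_1(w_0))$ and $s=mK|w_0|^{2m-2}$. By the choice of
$K$, $q<(1+h)/(1-h)$. The critical point equations for $w_0=x+iy$ are
\[
x\,\big(1+h+s-q(1-h)\big)=0,\qquad y\,\big(1-h+s-q(1+h)\big)=0.
\]
The first gives $x=0$. If $y\neq0$, then by the second the Hessian of
$\phi_0-\phi_1$ at $w_0$ is a positive multiple of the diagonal matrix with
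entries $1+h+s-q(1-h)$ and $(2m-2)s$. Both are positive, contrary to the
claim. Therefore $w_0=0$, and $X$ parametrizes the leaf $\{w=0\}$. This shows
that $\mu=\lambda$.
\end{proof}

\begin{cor}\label{alldim}
Let $n\geq2$.
\begin{enumerate}
\item For every $\alpha\in(0,1)$ there is a ring in $\C^n$, bounded by strongly
convex real analytic hypersurfaces, for which $u\notin C^{2,\alpha}(R)$.
\item There are circular strongly convex domains $D_0,D_1\subset\C^n$ with real
analytic boundaries, arbitrarily $C^\infty$-close to the balls of radii $1$ and
$e$, for which $\Sigma$ is not smooth.
\end{enumerate}
\end{cor}

\begin{proof}
Use coordinates $(z,w,w')\in\C\times\C\times\C^{n-2}$ and put
$\psi=(|w|^2+|w'|^2)^m$.

For (1) take $r\in(2,2+\alpha)$. In the last proof add $|w'|^2$ to $P_0$ and
$P_1$, and replace $K|w|^{2m}$ by $K\psi$. The additional Jacobi fields along
$f=(e^\zeta,0,0)$ solve \eqref{RH} with $h=0$ and can be taken constant. So the
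exponent is still $\pi/r$, and Proposition \ref{obstruction} applies.

For (2) take $\lambda>0$ small with $\pi/\lambda$ not an integer, and put
$h=\sin\lambda$. Define $D_j$, inside the ball of radius $2e^j$, by
\[
\rho_j=e^{-2j}(|z|^2+|w|^2+|w'|^2)+(-1)^jh\,e^{-4j}\Re(w^2\overline z^2)-1<0.
\]
Again $\log|z|\leq j$ on $D_j$, and $f=(e^\zeta,0,0)$ gives a closed leaf. Write
the $w$-components of a field along it as $(e^\zeta J,e^{-\zeta}\Gamma)$. The
Jacobi condition becomes \eqref{RH}, and the same holds with $h=0$ for the
$w'$-components. By \eqref{modes} the exponent is $\lambda$. Choose
$2m>\pi/\lambda$, and apply Proposition \ref{obstruction} to $\rho_0$ and
$\rho_0+\epsilon\psi$, with $\epsilon>0$ as small as we wish.
\end{proof}

Proposition \ref{obstruction} only uses closed leaves. We have not shown that
$\pi/\mu$ is the exact threshold for most rings, and we leave this open.

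\begin{question}
Is $\sup\{r:u\in C^r(\oR)\}=\pi/\mu$ for a residual set of strongly linearly
convex rings?
\end{question}

\section{Interpolation of norms}

Let $N_0,N_1$ be complex norms on $\C^n$. For $0<\theta<1$, Calder\'on's
interpolated norm is
\[
N_\theta(z)=\inf_{f(\theta)=z}\ \max_{j=0,1}\ \sup_{\de_jS}N_j\circ f,
\]
where $f$ ranges over the bounded continuous maps $\oS\to\C^n$ which are
holomorphic in $S$. Its relation with the Monge-Amp\`ere equation is well
known (see \cite{Se}, \cite{BCKR}), and it gives the following consequence of
our results.

\begin{teo}\label{calderon}
If the unit spheres of $N_0$ and $N_1$ are smooth and strongly convex, there is
$\alpha>0$ such that all the norms $N_\theta$ are of class $C^{2,\alpha}$ away
from the origin. On the other hand $N_{1/2}$ need not be smooth away from the
origin, even if $N_0$ and $N_1$ are real analytic there and arbitrarily close
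to the Euclidean norm.
\end{teo}

\begin{proof}
Multiplying $N_1$ by a constant multiplies $N_\theta$ by a constant. So we may
assume that the open unit balls satisfy $D_0\Subset D_1$.

If $u(z)=\theta$, the stationary strip through $z$ shows that
$N_\theta(z)\leq1$. If $N_\theta(z)<1$, there is a competitor $f$ with values
in $D_1$ and with $f(\de_0S)\subset D_0$. Then $u(z)\leq\theta$ by
subharmonicity, and in fact $u(z)<\theta$, because $\{N_\theta<1\}$ is open and
$du\neq0$ in $R$. Hence $\{u=\theta\}$ is contained in the unit sphere of
$N_\theta$. It meets every ray from the origin, so the two sets coincide.

A norm has the same H\"older regularity, away from the origin, as its unit
sphere. The two assertions now follow from Theorem \ref{regularity} and
Corollary \ref{alldim}(2).
\end{proof}

\end{document}
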